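\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Bernoulli partitions of group frames]{Bernoulli partitions of group frames:\\ an equivariant Kadison--Singer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any countably infinite group. We prove that every operator
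in its von Neumann algebra can be paved in norm by a partition of $G$
that is an equivariant function of independent random labels. The number
of classes depends only on the accuracy. Consequently, every frame
generated by a representation of $G$ splits equivariantly into finitely
many Riesz sequences. Cosets of subgroups cannot do this, even for free
groups. We also show that every such frame can be undersampled
equivariantly, to a frame and to a Riesz sequence, at densities
arbitrarily close to the von Neumann dimension. No amenability, soficity
or localization is assumed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A frame is a redundant system of vectors, and two basic questions ask how
the redundancy can be removed. One is whether the frame splits into
finitely many stably independent pieces. This is Feichtinger's form of the
Kadison--Singer problem, solved by Marcus, Spielman and Srivastava
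\cite{MSS}. The other is how large one such piece can be. When the frame is
the orbit of a group, one wants answers that respect the group.

\begin{definition}
A family $\{e_i\}$ in a Hilbert space $\HH$ is a {\it frame} if
\[
a\|x\|^2\le\sum_i|\ip{x}{e_i}|^2\le b\|x\|^2\qquad(x\in\HH)
\]
for some $a,b>0$. It is a {\it Parseval frame} if $a=b=1$, and a
{\it Bessel sequence} if the upper bound holds. It is a {\it Riesz
sequence} if
$a\sum|f_i|^2\le\|\sum f_ie_i\|^2\le b\sum|f_i|^2$
for all finitely supported scalars $(f_i)$.
\end{definition}

\begin{definition}
Throughout, $G$ is a countably infinite group, $\lambda$ and $\rho$ are its
left and right regular representations, and $L(G)'=\rho(G)''$ is the
commutant of $\lambda(G)$. Let $\pi$ be a unitary representation of $G$.
We call $\xi$ a {\it Bessel, frame} or {\it Parseval frame vector} if
$\{\pi(g)\xi\}_{g\in G}$ has the corresponding property. Its {\it Gram
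operator} $A\in L(G)'$ has entries
$A_{g,g'}=\ip{\pi(g')\xi}{\pi(g)\xi}$.
\end{definition}

The Gram operator of a Parseval frame vector is a projection, and its trace
$d=\|\xi\|^2$ is the von Neumann dimension of the representation
\cite{HL}. Dutkay, Han and Picioroaga \cite{DHP} treated both questions by
means of subgroups. Suppose $G$ is ICC, $d=1/N$, and $G$ has a subgroup of
index $N$. They found a Parseval frame vector whose orbit splits along the
cosets into $N$ orthogonal bases. They deduced that every frame
representation of a free group has some frame vector with the Feichtinger
property.

That method chooses the vector, and it needs subgroups of finite index,
which an infinite simple group does not have. For a prescribed vector,
cosets fail even in free groups (Proposition \ref{cosets}). The theorem of
\cite{MSS} applies to every vector, but gives a partition with no symmetry.
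We show that symmetry can always be retained, with cosets replaced by the
following sets.

\begin{definition}
Let $\omega=(\omega_g)_{g\in G}$ be independent uniform labels in $[0,1]$,
on which $G$ acts by left translation. A {\it Bernoulli set}, or factor of
i.i.d.\ set, is a measurable map $\omega\mapsto S(\omega)\subset G$ with
$S(g\omega)=gS(\omega)$. Its {\it density} $\mu(S)$ is the probability
that $e\in S$. A {\it Bernoulli $r$-coloring} is a partition of $G$ into
$r$ Bernoulli sets, called its {\it classes}. A {\it $p$-sample} is a
Bernoulli set that contains the elements of $G$ independently, each with
probability $p$.
\end{definition}

Like a randomly translated coset partition, a Bernoulli coloring has a
translation invariant law. In addition, each element computes its own color
from the labels, by the same rule as every other element.

The paper has two further sections. In Section \ref{general} we prove the
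main result, Theorem \ref{main}: every self-adjoint contraction in $L(G)'$
with zero diagonal is paved to norm $\eps$ by a Bernoulli coloring with
$O(\eps^{-7})$ classes. In Section \ref{frames} we turn to frames.
Theorem \ref{under} undersamples any Parseval frame vector to a Riesz
sequence of density at least $d-\eps$ and to a frame of density at most
$d+\eps$, with bounds depending only on $\eps$. Corollary \ref{states}
gives unique extension of pure states for the Bernoulli shift, and
Corollary \ref{feich} is the equivariant Feichtinger theorem.

The closest earlier work concerns paving over maximal abelian subalgebras.
Popa and Vaes \cite{PV} proved that norm paving fails for every such
subalgebra of a separable $II_1$ factor. They conjectured a weaker property,
in which a projection of small trace may be discarded, and a recent
preprint \cite{OAI} proves that conjecture. It yields invariant random
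pavings of $G$ as weak limits. However, weak limits of Bernoulli colorings
need not be Bernoulli, and the discarded projection need not be supported
on a small subset of $G$. In Theorem \ref{main} nothing is discarded and
the paving lies in the Bernoulli shift itself. To our knowledge this is new
even for $G=\mathbb Z$. Sampling near the critical density has been studied
for exponentials \cite{NOU} and for coherent systems, for example on groups
of polynomial growth \cite{BV}. Theorem \ref{under} holds for all countable
groups.

\begin{definition}
We fix the following notation. Let $\M$ be the algebra of essentially
bounded measurable maps $x$ from the label space to $B(l^2(G))$ with
$x(g\omega)=\lambda(g)x(\omega)\lambda(g)^*$. This is the crossed product
of the Bernoulli shift. It has the faithful normal trace
$\tau(x)=\E\ip{x\delta_e}{\delta_e}$, with associated norms $\|\cdot\|_1$
and $\|\cdot\|_2$. The nonrandom elements form $L(G)'$, and the diagonal
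elements form an abelian algebra $\D$. A Bernoulli set $S$ gives a
projection $1_S\in\D$ of trace $\mu(S)$. For a coloring $\sigma$ we put
$x_\sigma=\sum_S1_Sx1_S$, summed over its classes. Statements about random
objects hold almost surely.

A label can encode countably many independent labels. We may therefore
adjoin, countably many times, {\it fresh} labels independent of everything
already constructed.

Fix a left invariant integer valued metric on $G$ with finite balls. An
operator has {\it range at most $R$} if its entries vanish at distances
greater than $R$. The operators of finite range form a strongly dense
$*$-subalgebra of $L(G)'$.
\end{definition}

We use the following theorem, which combines Theorem 4.1, Corollary 4.4 and
Theorem 5.1 of \cite{MSS}.

\begin{theorem}[\cite{MSS}]\label{mss}
Let $v_1,\dots,v_n$ be independent finitely supported random vectors in
$\mathbb C^m$. Then $\E\det(x-\sum v_iv_i^*)$ has only real roots. If
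$\sum\E v_iv_i^*=I$ and $\E\|v_i\|^2\le a$ for all $i$, then these roots
are at most $(1+\sqrt a)^2$.
\end{theorem}

\section{General theory: A new paving theorem}\label{general}

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. Let $G$ be a
countably infinite group, let $T\in L(G)'$ be self-adjoint with
$\|T\|\le1$ and $\tau(T)=0$, and let $0<\eps<1$. Then there is a Bernoulli
coloring with at most $C\eps^{-7}$ classes such that
\[
\|1_ST1_S\|\le\eps\qquad\text{for every class }S.
\]
\end{theorem}

The proof has three stages. We first pave outside a spectral subspace of
small trace. We then exchange that subspace for a subset of $G$ of small
density. Finally we glue infinitely many such partial pavings into a total
one, without using more and more colors.

Up to the constants, the first stage is a special case of \cite{OAI}. We
include a short independent proof. Power sums of roots were used to round
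interlacing families in \cite{AOSS}, and the recursion below is modeled on
that of \cite{HeL}.

\begin{proposition}\label{soft}
Let $A\in L(G)'$ with $0\le A\le1$, let $r\ge1$, and put
$\beta=(r^{-1/2}+\tau(A)^{1/2})^2$. For every $\kappa>0$ there is a
Bernoulli $r$-coloring $\sigma$ with $\tau((A_\sigma-\beta)_+)\le\kappa$.
\end{proposition}

\begin{proof}
The map $x\mapsto\tau(x_+)$ is $1$-Lipschitz for $\|\cdot\|_1$, and
$\|x_\sigma\|_1\le\|x\|_2$. By Kaplansky's density theorem we may thus
assume that $A\ne0$ has range at most $R$.

{\it Finite polynomials.} Let $F\subset G$ be finite and let $\sigma$ be a
partial coloring. Complete it to a coloring $\hat\sigma$ by independent
uniform colors, and put
\[
P_F(x)=\E\det\big(x-(A|_F)_{\hat\sigma}\big).
\]
Write $A|_F$ as the Gram matrix of vectors $u_g$. Then
$(A|_F)_{\hat\sigma}$ is the Gram matrix of the independent vectors
$u_g\otimes e_{\hat\sigma(g)}$, so $P_F$ has real roots by Theorem
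\ref{mss}. The roots lie in $[0,1]$, because outside this interval all the
determinants have the same sign.

Adding a multiple of the identity shows that real-rootedness holds for
every Hermitian matrix in place of $A|_F$. Adding $t$ to the entry $A_{gg}$
shows that $P_F-tP_{F\setminus g}$ has real roots for every real $t$. Hence
$P_F/P_{F\setminus g}$ takes no real value on the upper half-plane. It is
asymptotic to $x$ at infinity, so it maps that half-plane into itself.
Therefore the roots of the two polynomials interlace, and
\[
q_F^g(x):=\frac{P_{F\setminus g}(x)}{P_F(x)}=\int\frac{d\nu_F^g(t)}{x-t}
\]
for a probability measure $\nu_F^g$ carried by the roots of $P_F$.

If $\sigma$ is empty, these roots are at most $\beta$. Indeed, complete
$(u_g)$ to a Parseval frame by vectors of squared norm at most $\tau(A)$.
Apply Theorem \ref{mss} to the vectors $\sqrt r\,u_g\otimes
e_{\hat\sigma(g)}$ of the enlarged family, and remove the added indices by
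interlacing.

{\it Locality.} Expanding the determinant by the cycle through $g$ gives
\[
\frac1{q_F^g}=x-A_{gg}-\sum_{\gamma=(g,g_1,\dots,g_l)}w(\gamma)
\prod_{i=1}^l q^{g_i}_{F\setminus\{g,g_1,\dots,g_{i-1}\}} .
\]
Here $\gamma$ runs over the cycles of distinct elements of $F$ with
$l\ge1$. The weight $w(\gamma)$ is the product of the entries of $A$ along
$\gamma$, times the probability that $\hat\sigma$ is constant on $\gamma$.
Each factor $q$ is $O(1/x)$. By induction on $k$, the coefficient of
$x^{-k-1}$ in $q_F^g$ depends only on $F$ and $\sigma$ within distance $kR$
of $g$.

Let $f$ be a real polynomial of degree $k$. It follows that
$\int f\,d\nu_F^g$ has a constant value $L(\sigma,g)$ for large $F$. This
value is equivariant in $(\sigma,g)$ and depends only on $\sigma$ within
distance $kR$ of $g$. Since $P_F'=\sum_gP_{F\setminus g}$, the sum
$\sum_{g\in F}\int f\,d\nu_F^g$ equals the sum of $f$ over the roots of
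$P_F$.

{\it Coloring one element.} Let $z=\beta+\kappa/2+i\eta$ with $\eta>0$. The
function $\phi(t)=\arg(z-t)\in(0,\pi)$ is increasing. Given $\alpha>0$,
choose $f$ with $|f-\phi|\le\alpha$ and $|f'-\phi'|\le\alpha$ on $[0,1]$.

Suppose $g$ is uncolored, and let $P_{F,s}$ be the polynomial obtained by
giving it the color $s$. The numbers $P_{F,s}(z)/P_{F\setminus g}(z)$ lie
in the upper half-plane, and their average is
$P_F(z)/P_{F\setminus g}(z)$. One of them has argument at most that of the
average. The argument of such a quotient is the sum of $\phi$ over the
roots of its numerator minus the sum over the roots of its denominator:
the two expressions are continuous in $z$, congruent modulo $2\pi$, and
agree at $i\infty$. So for some $s$, passing from $P_F$ to $P_{F,s}$ does
not increase the sum of $\phi$ over the roots.

Both polynomials are interlaced by $P_{F\setminus g}$, so their root
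counting functions differ by at most $1$. The sum of $f$ over the roots
therefore increases by at most $\alpha$. Taking $F$ large, we obtain a
color $s$ with
\begin{equation}\label{step}
\sum_{g'\in G}\big(L(\sigma^{g\to s},g')-L(\sigma,g')\big)\le\alpha .
\end{equation}

{\it Coloring the group.} Borel graphs of bounded degree have finite Borel
colorings \cite{KST}. Hence $G$ splits into finitely many Bernoulli sets,
in each of which distinct elements are more than $2kR$ apart. Treat these
sets in turn. On the current set $U$, give each $g$ the least color
satisfying \eqref{step}. Each $L(\cdot,g')$ depends on at most one element
of $U$. By translation invariance, $\E L(\sigma,e)$ increases by at most
$\alpha\mu(U)$.

Initially $\E L(\sigma,e)\le\phi(\beta)+\alpha$. At the end it equals
$\tau(f(A_\sigma))$. Thus $\tau(\phi(A_\sigma))\le\phi(\beta)+3\alpha$.
Since $\phi\ge\pi/2$ on $[\beta+\kappa/2,\infty)$, we get
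\[
\tau((A_\sigma-\beta)_+)\le\frac\kappa2+\frac2\pi\big(\phi(\beta)+3\alpha\big).
\]
This is at most $\kappa$ when $\eta$ and $\alpha$ are small.
\end{proof}

The next lemma is an equivariant relative of the selection theorems of
Bourgain and Tzafriri \cite{BT}. Its proof uses the moving barrier of
\cite{BSS}, placed off the real axis. The bound on the operator norm comes
from convexity as the barrier returns to the axis.

\begin{lemma}\label{delete}
For $0<p<1$ and $\eps,\gamma>0$ there is $\kappa>0$ with the following
property. Let $B$ be a Bernoulli set of positive density, and let $A\in\M$
satisfy $0\le A\le1_B$ and $\tau(A)\le\kappa\mu(B)$. Let $S$ be a
$p$-sample independent of $(A,B)$. Then there is a Bernoulli set $D$ with
\[
\mu(D)\le\gamma\mu(B),\qquad\|1_{S\setminus D}A1_{S\setminus D}\|\le p+\eps .
\]
\end{lemma}

\begin{proof}
Put $V=A^{1/2}$. The quantity $\|1_UA1_U\|=\|V1_UV\|$ is subadditive in the
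set $U$. It suffices to prove the lemma with the bound $t+\eps$, where
$t=-\log(1-p)$. Indeed, fresh labels split $S$ into $m$ sets, each a
$p/m$-sample, and $-m\log(1-p/m)\to p$.

We work in $1_B\M1_B$, with the trace normalized to be $1$ on $1_B$. Fix
$0<\alpha\le1/2$ and $\eta>0$, and put $b=(1-\alpha)^{-1}+\alpha$. For
self-adjoint $H$ let
\[
\Psi(H)=\tau(\arg(H+i\eta))=\im\tau(\log(H+i\eta))\ge0 .
\]
Using fresh labels, write $S=I_1\cup\dots\cup I_n$, where the $I_j$ are
$h$-samples, independent of each other and of $(A,B)$, and $(1-h)^n=1-p$.
Then $nh\le t$. Start with $H_0=\alpha$, and define successively
\begin{gather*}
\Gamma_j=(H_{j-1}+bh+i\eta)^{-1},\qquad k_j=\text{the diagonal of }V\Gamma_jV,\\
J_j=I_j\cap B\cap\{|k_j|\le\alpha\},\qquad H_j=H_{j-1}+bh-V1_{J_j}V .
\end{gather*}
Note that $I_j$ is independent of $(\Gamma_j,V,B)$. Taylor's formula gives
\begin{equation}\label{shift}
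\Psi(H_{j-1}+bh)=\Psi(H_{j-1})-bh\eta\|\Gamma_j\|_2^2+O_\eta(h^2).
\end{equation}

To estimate the effect of $J_j$, put $H(s)=H_{j-1}+bh-sV1_{J_j}V$ and
$K_s=1_{J_j}V(H(s)+i\eta)^{-1}V1_{J_j}$. Then
$\frac d{ds}\Psi(H(s))=-\im\tau(K_s)$. In the corner defined by $J_j$, the
resolvent identity gives $1+sK_s=(1-sK_0)^{-1}$, and this operator has norm
at most $1+1/\eta$. Write $K_0=k_j+O$ in that corner, and put
$u=(1-sk_j)^{-1}$, so that $\|u\|\le2$. Then
\[
(1-sK_0)^{-1}=u+s\,uOu+s^2uO(1-sK_0)^{-1}Ou .
\]
The middle term has zero diagonal. Two distinct elements lie in $I_j$ with
probability $h^2$, so $\|O\|_2^2\le h^2\eta^{-2}$. Integration over
$0\le s\le1$ therefore gives
\[
\Psi(H_j)-\Psi(H_{j-1}+bh)=\tau\big(1_{J_j}\arg(1-k_j)\big)+O_\eta(h^2).
\]
On $J_j$ we have $\arg(1-k_j)\le|\im k_j|/(1-\alpha)$. Also
$\tau(|\im k_j|)=\eta\|\Gamma_jV\|_2^2\le\eta\|\Gamma_j\|_2^2$. By
independence, the main term above is at most
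$h\eta\|\Gamma_j\|_2^2/(1-\alpha)$. Add \eqref{shift}, sum over $j$, and
use $\Psi(H_0)\le\eta/\alpha$. For large $n$ we obtain
\begin{equation}\label{energy}
\Psi(H_n)+\alpha\eta\sum_jh\|\Gamma_j\|_2^2\le2\eta/\alpha .
\end{equation}

Let $J=\bigcup_jJ_j$. We have
$\|k_j\|_1\le\|\Gamma_jV\|_2\|V\|_2\le\sqrt\kappa\,\|\Gamma_j\|_2$. By
Markov's inequality, Cauchy--Schwarz and \eqref{energy},
\[
\tau(1_{S\cap B}-1_J)\le\frac{\sqrt\kappa}\alpha\sum_jh\|\Gamma_j\|_2
\le\frac{\sqrt{2t\kappa}}{\alpha^2}.
\]
This bound does not depend on $\eta$. Next put $c=\alpha+bt$, so that
$V1_JV-c\le-H_n$. By \eqref{energy}, the spectral projection of $H_n$ for
$(-\infty,0]$ has trace at most $4\eta/(\pi\alpha)$. The min--max principle
and $V1_JV\le1$ give $\tau((V1_JV-c)_+)\le4\eta/(\pi\alpha)$.

Let $\eta\to0$, and let $w\in\D$ be a weak$^*$ limit point of the
projections $1_J$. For $0\le y\le1$ we have
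$\tau(y(V1_JV-c))\le4\eta/(\pi\alpha)$. Hence
\[
0\le w\le1_{S\cap B},\qquad VwV\le c,\qquad
\tau(1_{S\cap B}-w)\le\sqrt{2t\kappa}/\alpha^2 .
\]
Take $D=S\cap B\cap\{w<1-\alpha\}$. Then
$V1_{S\setminus D}V\le c/(1-\alpha)$ and
$\mu(D)\le\mu(B)\sqrt{2t\kappa}/\alpha^3$. Choose $\alpha$ so that
$c/(1-\alpha)\le t+\eps$, and then choose $\kappa$.
\end{proof}

For nonrandom operators of small enough trace, every Bernoulli set behaves
like a sample.

\begin{lemma}\label{spread}
Let $Z$ be a Bernoulli set and let $\eps,\gamma>0$. There is $\kappa>0$
such that, for every $A\in L(G)'$ with $0\le A\le1$ and $\tau(A)\le\kappa$,
some Bernoulli set $D$ satisfies
\[
\mu(D)\le\gamma,\qquad\|1_{Z\setminus D}A1_{Z\setminus D}\|\le\mu(Z)+\eps .
\]
\end{lemma}

\begin{proof}
We may assume $0<\mu(Z)<1$. Choose a Bernoulli set $Z'$ such that
membership of $g$ depends only on the labels within some distance $R$ of
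$g$, such that $\mu(Z\triangle Z')\le\gamma/3$, and such that
$\theta=\mu(Z')\in(0,1)$ is at most $\mu(Z)+\eps/2$.

Give the elements of $G$ fresh independent uniform colors in
$\{1,\dots,m\}$. Call $g$ {\it crowded} if another element within distance
$2R$ has the same color. For large $m$ the crowded elements have density at
most $\gamma/3$. Let $I$ be a fresh $\theta$-sample. Let $S_s$ consist of
the elements of color $s$ that are either uncrowded and in $Z'$, or crowded
and in $I$. Given the colors, the elements of color $s$ belong to $S_s$
independently, each with probability $\theta$. Thus $S_s$ is a
$\theta/m$-sample.

Apply Lemma \ref{delete} to each $S_s$, with $B=G$ and tolerances
$\eps/(2m)$ and $\gamma/(3m)$. Let $D$ be the union of the $m$ deleted
sets, the crowded set and $Z\triangle Z'$. Then $Z\setminus D$ is contained
in $\bigcup_s(S_s\setminus D)$, and subadditivity finishes the proof.
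\end{proof}

An element of $L(G)'$ need not be a norm limit of operators of finite
range. The next lemma, a form of the argument behind the up-down theorem
\cite[Section 2.4]{Ped}, controls the remainder.

\begin{lemma}\label{lusin}
Let $p\in L(G)'$ be a projection and let $0<\eps<1$. There is a strongly
convergent sum $X$ of positive finite range operators in $L(G)'$ with
$X\le1$, $p\le2X$ and $\tau(X)\le\tau(p)/2+\eps$.
\end{lemma}

\begin{proof}
Choose positive $a_n\in L(G)'$ of finite range with
$\|a_n-p\|_2\le2^{-n}\eps$, and put $s_n=a_1+\dots+a_n$. The function
$\theta(t)=t/(1+t)$ is operator monotone. By the resolvent identity it is
also $1$-Lipschitz for $\|\cdot\|_2$ on positive operators. So
$y_n=\theta(s_n)$ increases to some $y\le1$. From $\|s_n-np\|_2\le\eps$ we
get $\tau(y)\le\tau(p)+\eps$. Moreover $y\ge\theta(s_{2n}-s_n)$, and the
right side tends to $p$ in $\|\cdot\|_2$. Hence $y\ge p$.

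Put $y_0=0$. Each $y_n-y_{n-1}$ is a norm limit of finite range operators.
Choose $x_n\in L(G)'$ of finite range with
$y_n-y_{n-1}\le x_n\le y_n-y_{n-1}+2^{-n}\eps$, and take
$X=\frac12\sum x_n$.
\end{proof}

We can now remove the exceptional sets. Alternating two palettes on
separated layers is a familiar device in Borel combinatorics; see for
example \cite{CM}. Here the operator has infinite range, so all the layers
interact, and the main point is to bound the total interaction.

\begin{proposition}\label{glue}
Let $T_0\in L(G)'$ have finite range, and let $X\le1$ be a strongly
convergent sum of positive finite range operators in $L(G)'$. Let
$a,\eps>0$. Suppose that for every $\gamma>0$ there are a Bernoulli
$q$-coloring and a Bernoulli set $D$ with $\mu(D)\le\gamma$ such that
\begin{equation}\label{partial}
\|1_{S\setminus D}T_01_{S\setminus D}\|\le a,\qquad
\|1_{S\setminus D}X1_{S\setminus D}\|\le\eps
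\end{equation}
for every class $S$. Then there is a Bernoulli coloring with
$2q\lceil1/\eps\rceil$ classes, each of which satisfies
$\|1_ST_01_S\|\le a$ and $\|1_SX1_S\|\le144\eps$.
\end{proposition}

\begin{proof}
Let $c_\infty$ assign independent uniform colors from a set of size
$\lceil1/\eps\rceil$. We group consecutive terms of the given series into
finite blocks $X_0,X_1,\dots$, and write $W_k=\sum_{m\ge k}X_m$. At the
same time we construct integers $\ell_k\ge1$, Bernoulli $q$-colorings
$c_k$, and Bernoulli sets $D_k$ and
\[
Z_k=\{g:\dist(g,D_k)<(k+1)\ell_k\}\qquad(k\ge0)
\]
with the following properties.
\begin{enumerate}
\item[(a)] $T_0,X_0,\dots,X_k$ have range at most $\ell_k$, and
$\mu(Z_k)\le4^{-k-2}\eps$.
\item[(b)] The classes of $c_k$ satisfy \eqref{partial} with $D=D_k$.
\item[(c)] $\|1_{S\setminus D_k}W_{k+2}1_{S\setminus D_k}\|\le2\eps$ for
each class $S$ of $c_\infty$.
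\item[(d)] $\|1_{Z_{k-1}\setminus D_k}W_{k+2}1_{Z_{k-1}\setminus D_k}\|
\le4^{-k}\eps$ if $k\ge1$.
\end{enumerate}
Start with any first block $X_0$. At stage $k$ the blocks $X_0,\dots,X_k$
are known. Choose $\ell_k$, and then $\gamma_k>0$ so small that
$\mu(D_k)\le\gamma_k$ implies the density bound in (a). The traces of the
tails of the series tend to zero. By Lemma \ref{spread}, we can make the
block $X_{k+1}$ so long that (c) and (d) hold outside a set of density at
most $\gamma_k/2$. The hypothesis provides $c_k$ with an exceptional set of
density at most $\gamma_k/2$. Let $D_k$ be the union of these two sets.

{\it The coloring.} Define
\[
h_k(g)=\max\big(0,\ k+1-\lfloor\dist(g,D_k)/\ell_k\rfloor\big),\qquad
h(g)=\max_kh_k(g).
\]
The support of $h_k$ is $Z_k$, so the {\it level} $h(g)$ is finite by the
Borel--Cantelli lemma. Elements of $D_k$ have level at least $k+1$. Thus
\begin{equation}\label{avoid}
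g\notin D_k\quad\text{whenever }k\ge h(g).
\end{equation}
Give $g$ the color $\big(c_\infty(g),\ c_{h(g)}(g),\ h(g)\bmod2\big)$.

Fix a class $S$ and a typical realization of the labels. For a finitely
supported function $f$ on $S$, let $f_j$ be its restriction to level $j$.
By (b) and \eqref{avoid},
\begin{equation}\label{level}
\|X^{1/2}f_j\|\le\sqrt\eps\,\|f_j\| .
\end{equation}
Each $h_k$ changes by at most $1$ over a distance $\ell_k$. So $h$ changes
by at most $1$ across a nonzero entry of $T_0$. Distinct levels of $S$
differ by at least $2$. Hence $1_ST_01_S$ is the direct sum of its
compressions to the levels, and its norm is at most $a$ by (b) and
\eqref{avoid}.

It remains to estimate $X$. By \eqref{level} it suffices to prove
\begin{equation}\label{goal}
\|X^{1/2}f\|\le11\sqrt\eps\,\|f\|\qquad\text{when }f_0=0 .
\end{equation}
For $h(g)>0$, let $\nu(g)$ be the least $k$ with $h(g)=h_k(g)$. Write
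$f^k$, $f^{<m}$ and $f^{\ge m}$ for the restrictions of $f$ to the sets
where $\nu=k$, $\nu<m$ and $\nu\ge m$. Put $f^k=0$ for $k<0$. The function
$f^k$ is supported in $Z_k$, on levels at most $k+1$.

{\it The terms with $\nu<m$.} We claim that
\begin{equation}\label{low}
\Big(\sum_m\|X_m^{1/2}f^{<m}\|^2\Big)^{1/2}\le5\sqrt\eps\,\|f\| .
\end{equation}
Write $f^{<m}=f^{<m-2}+f^{m-2}+f^{m-1}$. By \eqref{avoid}, $f^k$ is
supported in $Z_k\setminus D_{k+1}$. Minkowski's inequality and (d) give
\[
\Big(\sum_m\|X_m^{1/2}f^{<m-2}\|^2\Big)^{1/2}
\le\sum_k\|W_{k+3}^{1/2}f^k\|
\le\sum_k2^{-k-1}\sqrt\eps\,\|f^k\|\le\sqrt\eps\,\|f\| .
\]
For the other two terms, split $f^k=f'+f''$, where $f'$ is the part on
levels at most $k-1$. If $f'\ne0$, then $k\ge2$, and $f'$ is supported in
one class of $c_\infty$ and outside $D_{k-1}$. So (c) gives
$\|W_{k+1}^{1/2}f'\|\le\sqrt{2\eps}\,\|f'\|$. Only one of the levels $k$
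and $k+1$ occurs in $S$, so \eqref{level} applies to $f''$. Consequently
$\|W_{k+1}^{1/2}f^k\|^2\le3\eps\|f^k\|^2$. Since
$X_{k+1},X_{k+2}\le W_{k+1}$, we obtain
\[
\sum_m\|X_m^{1/2}f^{m-i}\|^2\le3\eps\|f\|^2\qquad(i=1,2).
\]
As $1+2\sqrt3<5$, this proves \eqref{low}.

{\it The terms with $\nu\ge m$.} Suppose that $\nu(g),\nu(g')\ge m$ and
$(X_m)_{g,g'}\ne0$. Then $\dist(g,g')\le\ell_{\nu(g)}$, so
$h(g')\ge h_{\nu(g)}(g')\ge h(g)-1$. The same holds with $g$ and $g'$
exchanged. If both lie in $S$, they therefore have the same level. Thus
\[
\|X_m^{1/2}f^{\ge m}\|^2=\sum_j\|X_m^{1/2}f_j^{\ge m}\|^2 .
\]
Now $f_j^{\ge m}=f_j-f_j^{<m}$. Using \eqref{level}, and \eqref{low} for
the function $f_j$, we get
$\sum_m\|X_m^{1/2}f_j^{\ge m}\|^2\le36\eps\|f_j\|^2$. Sum over $j$ and
combine the result with \eqref{low}. This gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a self-adjoint contraction $T_0\in L(G)'$ of finite range with
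$\|T-T_0\|_2\le\eps^2$. The spectral projection $p$ of $|T-T_0|$ for
$(\eps,2]$ has trace at most $\eps^2$. Lemma \ref{lusin}, with tolerance
$\eps/2$, gives $X$ with $\tau(X)\le\eps$ and
\begin{equation}\label{remainder}
\pm(T-T_0)\le\eps+2p\le\eps+4X .
\end{equation}

Put $r=\lceil\eps^{-2}\rceil$ and $N=\lceil\eps^{-1}\rceil$. Apply
Proposition \ref{soft} to $A_\pm=(1\pm T_0)/2$ with $r$ colors each, and to
$X$ with $N$ colors. Since $|\tau(T_0)|\le\eps$, the corresponding values
of $\beta$ are at most $\frac12+\frac72\eps$ and $4\eps$. Let $Y$ be the
average of the three positive parts in that proposition. Then $0\le Y\le1$,
and $\tau(Y)$ can be made as small as we wish. On each class $U$ of the
common refinement of the three colorings,
\[
1_UA_\pm1_U\le1_U\big(\tfrac12+\tfrac72\eps+3Y\big)1_U,\qquad
1_UX1_U\le1_U(4\eps+3Y)1_U .
\]

Refine further by a fresh independent uniform $N$-coloring, whose classes
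are $1/N$-samples. Given $\gamma>0$, take $\tau(Y)$ small enough for Lemma
\ref{delete}. Outside a set of density at most $\gamma$, the compression of
$Y$ to each class then has norm at most $2\eps$. So \eqref{partial} holds
with $q=r^2N^2$ and with the bounds $19\eps$ and $10\eps$.

Proposition \ref{glue} gives a Bernoulli coloring with at most
$2r^2N^3\le64\eps^{-7}$ classes. By \eqref{remainder}, each class satisfies
\[
\|1_ST1_S\|\le19\eps+\eps+4\cdot1440\eps\le6000\eps .
\]
Replacing $\eps$ by $\eps/6000$ completes the proof.
\end{proof}

\begin{remark}
(i) A common refinement for the real and imaginary parts paves every
$T\in L(G)'$ with $\tau(T)=0$. By \cite[Section 3]{PV}, the theorem is
false with $\M$ in place of $L(G)'$.

(ii) We have not obtained the optimal number of classes. Without
equivariance the optimal order is $\eps^{-2}$ \cite{RS}, and we do not know
whether Bernoulli colorings attain it.
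\end{remark}

\section{Parseval frames and Bernoulli sets}\label{frames}

We first explain why subgroups have to be abandoned once the vector is
prescribed. The example is the one known for $\mathbb Z$ \cite{HKW,BS},
placed inside a larger group.

\begin{proposition}\label{cosets}
Suppose $G$ has an element of infinite order, and let $0<\eps<1$. There are
a representation $\pi$ and a Parseval frame vector $\xi$ with
$\|\xi\|^2>1-\eps$ such that no coset of a finite index subgroup indexes a
Riesz sequence in the orbit of $\xi$.
\end{proposition}

\begin{proof}
Let $u$ have infinite order. Choose an open set $E\subset\mathbb T$ of
measure less than $\eps$ that contains all roots of unity. Let $P$ be the
spectral projection of $\rho(u)$ for $\mathbb T\setminus E$. Let $\pi$ be
the restriction of $\lambda$ to $Pl^2(G)$, and put $\xi=P\delta_e$. The
Gram operator of $\xi$ is $P$, and $\|\xi\|^2>1-\eps$.

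Every coset of a finite index subgroup contains a set
$g\langle u^n\rangle$ with $n\ge1$. Identify $l^2(g\langle u\rangle)$ with
$L^2(\mathbb T)$ so that $\rho(u)$ is multiplication by $z$. Then
$l^2(g\langle u^n\rangle)$ consists of the functions of $z^n$. Some nonzero
function of $z^n$ is supported in $E$, and $P$ annihilates it.
\end{proof}

Bernoulli sets, in contrast, undersample every Parseval frame vector down
to the dimension of its representation.

\begin{theorem}\label{under}
For $0<\eps<1$ there is $c(\eps)>0$ with the following property. Let $\pi$
be a unitary representation of $G$ on $\HH$ with a Parseval frame vector
$\xi$, and put $d=\|\xi\|^2$. There are Bernoulli sets $\Lambda_-$ and
$\Lambda_+$ such that:
\begin{enumerate}
\item $\mu(\Lambda_-)\ge d-\eps$, and $\{\pi(g)\xi\}_{g\in\Lambda_-}$ is a
Riesz sequence with lower bound $c(\eps)$;
\item $\mu(\Lambda_+)\le d+\eps$, and $\{\pi(g)\xi\}_{g\in\Lambda_+}$ is a
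frame for $\HH$ with lower bound $c(\eps)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ be the Gram projection. Suppose $\Lambda$ is a Bernoulli set with
$1_\Lambda P1_\Lambda\ge c1_\Lambda$, where $0<c\le1$, and suppose
$\mu(\Lambda)<d-\eps$. We will enlarge it. The range projection of
$P1_\Lambda$ has trace $\mu(\Lambda)$. Its complement $Q$ in $P$ has
$\tau(Q)>\eps$ and $Q1_\Lambda=0$. Hence $U=\{g:Q_{gg}\ge\eps/2\}$ is
disjoint from $\Lambda$ and has density at least $\eps/2$.

Let $\kappa<1$ be given by Lemma \ref{delete} for $p=\eps/8$ and the
tolerances $\eps/8$ and $\eps/16$. Let $B$ be the intersection of $U$ with
a fresh $\kappa^2$-sample, and let $O$ be the off-diagonal part of
$1_BQ1_B$. Then $\|O\|\le1$ and
$\|O\|_2^2\le\kappa^4\mu(U)=\kappa^2\mu(B)$. So
$\tau(|O|)\le\kappa\mu(B)$. Apply Lemma \ref{delete} to $|O|$ and a fresh
$\eps/8$-sample $S$, and put $J=(B\cap S)\setminus D$. We obtain
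\[
\mu(J)\ge\frac\eps{16}\,\mu(B)\ge\frac{\kappa^2\eps^2}{32},\qquad
1_JQ1_J\ge\frac\eps4\,1_J .
\]
For $f=f_\Lambda+f_J\in l^2(\Lambda\cup J)$ it follows that
\[
\|Pf\|\ge\|Qf_J\|\ge\tfrac12\sqrt\eps\,\|f_J\|,\qquad
\sqrt c\,\|f_\Lambda\|\le\|Pf\|+\|f_J\| .
\]
Thus $\Lambda\cup J$ has lower Riesz bound $c\eps/25$.

Start from $\Lambda=\emptyset$ and $c=1$. The density reaches $d-\eps$
after a number of enlargements bounded in terms of $\eps$ alone. This
proves (1).

The argument applies to any projection in $L(G)'$. Applied to $1-P$, it
gives $\Lambda$ with $\mu(\Lambda)\ge1-d-\eps$ and
$\|P1_\Lambda\|^2\le1-c(\eps)$. Its complement $\Lambda_+$ satisfies
$P1_{\Lambda_+}P\ge c(\eps)P$, which is (2).
\end{proof}

\begin{remark}
(i) The threshold $d$ is exact. The left and right support projections of
$P1_\Lambda$ have the same trace. So a Bernoulli set that indexes a Riesz
sequence has density at most $d$, and one that indexes a frame has density
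at least $d$. In either case, equality makes the family a Riesz basis.

(ii) One cannot take $\eps=0$, even for $G=\mathbb Z$. Indeed, there is a
bounded set $E\subset\mathbb R$ of positive measure for which $L^2(E)$ has
no Riesz basis of exponentials \cite{KNO}, and it can be rescaled into the
circle.

(iii) Every frame vector is the image of a Parseval frame vector under an
invertible operator commuting with $\pi(G)$. The theorem therefore holds
for all frame vectors, with $d$ the von Neumann dimension and with
$c(\eps)$ multiplied by the lower frame bound.
\end{remark}

We return to paving. In the language of Kadison and Singer, Theorem
\ref{main} has the following consequence.

\begin{corollary}\label{states}
Every pure state of $\D$ has a unique state extension to the $C^*$-algebra
generated by $\D$ and $L(G)'$.
\end{corollary}

\begin{proof}
Let $\varphi$ be an extension, with GNS vector $\zeta$. Purity on $\D$
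gives $a\zeta=\varphi(a)\zeta$ for $a\in\D$. Every Bernoulli coloring has a
class $S$ with $\varphi(1_S)=1$, and then
$\varphi(T)=\varphi(1_ST1_S)$. By Theorem \ref{main}, $\varphi=\tau$ on
$L(G)'$.

The closure of $L(G)'\zeta$ is therefore the standard representation of
$L(G)'$, with orthonormal basis $\{\rho(g)\zeta\}$. Since $\rho(g)$
normalizes $\D$, we have
$a\rho(g)\zeta=\varphi(\rho(g)^*a\rho(g))\rho(g)\zeta$ for $a\in\D$. This
subspace is thus the whole GNS space, and the representation is determined
by $\varphi|_\D$.
\end{proof}

We close with the Feichtinger decomposition sought in \cite{DHP}, now
equivariant and valid for every group and every vector.

\begin{corollary}\label{feich}
Let $\xi\ne0$ be a Bessel vector with bound $b$ for a unitary
representation $\pi$ of $G$, and let $0<\eps<1$. There is a Bernoulli
coloring with at most $C\big(b/(\eps\|\xi\|^2)\big)^7$ classes such that,
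for every class $S$, the family $\{\pi(g)\xi\}_{g\in S}$ is a Riesz
sequence with bounds $(1-\eps)\|\xi\|^2$ and $(1+\eps)\|\xi\|^2$.
\end{corollary}

\begin{proof}
The Gram operator satisfies $0\le A\le b$ and $\tau(A)=\|\xi\|^2$. Apply
Theorem \ref{main} to $(A-\|\xi\|^2)/b$ with accuracy $\eps\|\xi\|^2/b$.
\end{proof}

\end{document}
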